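\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection.\alph{subsection}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}{Definition}[section]
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Tr{\operatorname{Tr}}
\def\up{\uparrow}
\def\dn{\downarrow}

\title{Bounded Fluctuations and Crystalline Order\\
in the Two-Dimensional Quantum Dimer Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Rokhsar--Kivelson quantum dimer model on the square
lattice is a valence bond crystal for every resonance amplitude $t>0$ and
every potential $V\le 0$. This includes the purely kinetic model, $V=0$,
which has no small parameter and no classically preferred pattern. In every
translation invariant state of minimal energy density, the height differences
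have variance bounded by an absolute constant. It follows that the state has
a cyclic factor and is not mixing, and that there are at least four ground
states of period two. The corresponding results hold for quantum square ice,
the spin $1/2$ quantum link model of a $U(1)$ gauge field. The main step shows
that tilting the height function by $u$ costs an energy density of at least
$ct|u|^3$. It uses a form of Gaussian domination in which the attraction
across the reflection line is generated by the kinetic term.
\end{abstract}

\section{Introduction}

Discrete charges which fluctuate too little have to order. On the line this
is a theorem of Aizenman, Goldstein and Lebowitz~\cite{AGL}: tight charge
fluctuations, together with an arithmetic condition on the mean density,
force a periodic or quasi-periodic structure. The theorem explains both the
Wigner lattice of one-dimensional jellium and the dimerization of Affleck's
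antiferromagnetic chains~\cite{AN,ADW}, and the mechanism extends to
tubes~\cite{AJJ}. No counterpart in higher dimensions was apparent
in~\cite{AGL}.

We show here that the same mechanism produces valence bond crystals in two
dimensions. The charge in an interval is replaced by the flux through a
curve, that is, by an increment of a height function. In one dimension the
boundedness of the fluctuations was a hypothesis. Here it is the main thing to
be proved, and we prove it for the following two systems.

\medskip
\noindent{\bf a) Quantum dimers:} The model of Rokhsar and
Kivelson~\cite{RK} has as an orthonormal basis the dimer coverings of the
square lattice. A plaquette $x$ is \emph{flippable} if two of its sides carry
dimers. Let $R_x$ rotate these two dimers, and let it annihilate the
coverings in which $x$ is not flippable. Then $P_x=R_x^2$ is the projection
onto coverings in which $x$ is flippable. The Hamiltonian is
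\begin{equation}\label{H}
H=\sum_x\,(-tR_x+VP_x),\qquad t>0 .
\end{equation}
The model was introduced to describe a liquid of resonating valence bonds.
The point $V=0$ is of particular interest. Read and Sachdev~\cite{RS}
obtained it as the large-$N$ description of the $SU(N)$ antiferromagnet on the
square lattice, which is the planar version of the spin chains
in~\cite{AGL}.

At $V=t$ the equal superposition of coverings is a ground state, and it is a
liquid. For $V<t$ the model is expected to crystallize. The heuristic reason
is that it is a compact $U(1)$ gauge theory in $2+1$ dimensions, or dually a
random surface in three dimensions, and such a surface should be
smooth~\cite{Pol,FK}. Numerical studies find a crystal, though they have
disagreed on whether it is columnar, plaquette-like, or
mixed~\cite{Sa,LCR,Sy,RPM,Ba}.

\medskip
\noindent{\bf b) Quantum square ice:} Here the basis consists of the
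orientations of the bonds with two arrows entering each vertex. A plaquette
is flippable if its four arrows circulate around it, and $R_x$ reverses them.
The Hamiltonian is again \eqref{H}. This system is also known as the spin
$1/2$ $U(1)$ quantum link model. Numerically it has two ordered phases, which
meet near $V=-0.36\,t$~\cite{SMP,BJWW}.

\medskip
The closest rigorous result known to us is that of Giuliani and
Lieb~\cite{GL}. Using reflection positivity, they proved columnar order at low
temperature in quantum dimer models with an attractive potential and a
sufficiently small resonance term. In that regime the order is inherited from
a classical ground state. At $V=0$ all coverings have the same classical
energy, and any order is due to quantum fluctuations alone. Theorems of the
Lieb--Schultz--Mattis type~\cite{Ha} do not distinguish a crystal from a
gapless or topological liquid. The proof of confinement by G\"opfert and
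Mack~\cite{GM} concerns the Villain action, whose dual surface has Gaussian
weights. Contour methods for classical surfaces with hard
constraints~\cite{Pe,PS} require a large coordination number.

Our proof covers all $V\le 0$ at once. It builds on Gaussian
domination~\cite{FSS,FILS}, and on the principle that a bound on the static
response, combined with the uncertainty relation, controls ground state
fluctuations~\cite{DLS,KLS,PiSt}. Gaussian domination needs an attractive
coupling between the observable of interest and its mirror image, and at $V=0$
the Hamiltonian contains none. We extract one from brief back-and-forth flips
of a plaquette. The resulting energy bound is cubic in the tilt rather than
quadratic, but in two dimensions any power less than four is enough.

\section{Formulation and results}

\subsection{Heights, ground states and cyclic factors}

We label the plaquettes by $x\in\Z^2$ and call them \emph{sites}. Two sites
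are neighbors, and form an \emph{edge}, if the plaquettes share a bond. A site
is even if $x_1+x_2$ is even.

In both models a configuration is equivalent to a height function $h$ on the
sites, defined up to an additive constant (see, e.g., \cite{Th,Sh}). The
height functions are those which satisfy
\begin{equation}\label{height}
h_y-h_x\in\{\alpha_{xy},\ \alpha_{xy}-1\}\qquad\text{for all neighbors }x,y,
\end{equation}
where the numbers $\alpha_{xy}=1-\alpha_{yx}$ are as follows.
\begin{itemize}
\item For dimers, $\alpha_{x,x\pm e_1}=\frac14$ and
$\alpha_{x,x\pm e_2}=\frac34$ when $x$ is even. The bond between $x$ and $y$
carries a dimer if and only if $|h_y-h_x|=\frac34$.
\item For ice, $\alpha_{xy}=\frac12$. The sign of $h_y-h_x$ tells whether the
arrow crossed on the way from $x$ to $y$ points to the left or to the right.
\end{itemize}
A site is flippable exactly when it is a local extremum of $h$. The operator
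$R_x$ raises $h_x$ by $1$ at a local minimum and lowers it by $1$ at a local
maximum.

The translation $T_a$, $a\in\Z^2$, of the dimers or arrows replaces $h$ by
$h_{\cdot+a}$, with one exception: for dimers and odd $a$ it replaces $h$ by
$-h_{\cdot+a}$.

By a \emph{state} we mean a state $\langle\cdot\rangle$ on the quasi-local
algebra with one two-level system per bond, in which the dimer (or ice)
constraint holds with probability one. Its restriction to the diagonal
observables is a probability measure $\mu$ on configurations. We write
$\|\cdot\|_2$ for the norm in $L^2(\mu)$, and call two states mutually singular
if their measures are. The energy density of a periodic state is the average
of $\langle -tR_x+VP_x\rangle$ over a period.

\begin{df}
A periodic state is a \emph{ground state} if its energy density takes the
smallest possible value, denoted $e_0$.
\end{df}

Translation invariant ground states exist, by compactness and averaging. They
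include all translation invariant limits of ground states on the tori used
below; see Lemma~\ref{lem:torus}. Following~\cite{AGL}, we say that $\mu$ has
a \emph{cyclic factor} of period two under $T_a$ if there is a measurable
function $\Psi$ with $|\Psi|=1$ and $\Psi\circ T_a=-\Psi$ almost surely.

\subsection{Results}

Throughout, $L$ is a power of $2$, and $h^L_x$ is the average of $h$ over the
square $x+\{0,\dots,2L-1\}^2$. The letters $C$ and $c$ denote positive
absolute constants. In particular they do not depend on $t$, $V$ or the state.

\begin{thm}\label{thm:1}
Consider either model, with $t>0$ and $V\le0$. In every translation invariant
ground state, for all $x,y\in\Z^2$ and all $L$,
\begin{equation}\label{bounded}
\langle (h_x-h_y)^2\rangle\le C,\qquad
\langle (h^L_x-h^L_y)^2\rangle\le C\,L^{-2/5}.
\end{equation}
\end{thm}

The second result converts this bound into symmetry breaking. The order
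parameter is the local diagonal observable
\begin{equation}
\Psi_L=\exp\big[\,2\pi i\,(h_0-h_0^L+\tfrac18)\,\big].
\end{equation}

\begin{thm}\label{thm:2}
Under the same assumptions:
\begin{enumerate}
\item[a.] The limit $\Psi=\lim_{L\to\infty}\Psi_L$ exists almost surely, and
\begin{equation}\label{cyc}
\begin{array}{lll}
\Psi\circ T_{e_1}=\overline\Psi,\quad & \Psi\circ T_{e_2}=-\overline\Psi\quad
 &\text{for dimers},\\[2pt]
\Psi\circ T_{e_1}=-\Psi, & \Psi\circ T_{e_2}=-\Psi &\text{for ice}.
\end{array}
\end{equation}
Thus $\mu$ has a cyclic factor of period two, under $T_{e_1+e_2}$ for dimers
and under $T_{e_1}$ for ice.
\item[b.] The state has crystalline long-range order. For dimers and all even
$a$,
\begin{equation}\label{lro}
\big|\langle\,\overline{\Psi_L}\;(\Psi_L\circ T_a)\,\rangle-(-1)^{a_1}\big|
\le C\,L^{-1/5}.
\end{equation}
For ice the same holds for all $a$, with $(-1)^{a_1+a_2}$ in place of
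$(-1)^{a_1}$.
\item[c.] The state is the even mixture of two mutually singular ground
states, which are invariant under $(2\Z)^2$ and are exchanged by a
translation. The dimer model has at least four mutually singular ground states
invariant under $(2\Z)^2$.
\end{enumerate}
\end{thm}

In particular, for $V\le0$ no translation invariant ground state is pure or
mixing. This excludes a liquid of resonating valence bonds, whether gapped or
gapless. For dimers, the real and imaginary parts of $\Psi$ carry the wave
vectors $(0,\pi)$ and $(\pi,0)$ expected of a valence bond crystal.

\subsection{Remarks}

\noindent 1) Some restriction on $V$ is necessary. At $V=t$ each term of
\eqref{H} is nonnegative, and the uniform dimer measure gives a ground state
which is mixing and has logarithmically growing height
variance~\cite{KOS}. The range $0<V<t$ remains open, since reflection
positivity is not available there.

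\smallskip
\noindent 2) The theorems do not decide between the columnar, plaquette and
mixed crystals, which correspond to different values of $\Psi$. Nor do they
give a spectral gap or a string tension. The order is detected by $\Psi_L$ for
a fixed $L$; we do not prove that the two-dimer correlation detects it.

\smallskip
\noindent 3) The bounds are uniform in $V/t\in(-\infty,0]$. The transition
between the two ordered phases of quantum square ice resembles a deconfined
critical point, at which both orders would vanish, and simulations were used
in~\cite{BJWW} to argue that it is not one. Theorem~\ref{thm:2} shows that
crystalline order survives at that point.

\smallskip
\noindent 4) The dimension is essential. The analogous model on the line is
the spin $1/2$ XX chain, whose height variance grows logarithmically. The
square lattice enters through the identities \eqref{lin1} and \eqref{lin2}
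below. We do not treat the honeycomb lattice.

\section{Derivation}

There are two steps. The first shows that a state in which the mean height is
tilted has a definite excess energy. The second shows that if the ground state
had large fluctuations, then a gentle measurement would produce a tilted state
with less excess energy than that. From now on $t=1$ and $v=-V\ge0$.

We use the coordinates
\[
u(x)=(x_1,x_2)\ \text{ for dimers},\qquad
u(x)=(x_1+x_2,\ x_1-x_2)\ \text{ for ice}.
\]
A \emph{mirror} is a line of sites $\{u_i=j\}$, with $i\in\{1,2\}$ and
$j\in\Z$. The reflection $\theta:u_i\mapsto 2j-u_i$ preserves adjacency, parity
and the numbers $\alpha_{xy}$. Hence $h\mapsto h\circ\theta$ is a symmetry of
the model. Along an edge each $u_i$ changes by at most $1$, so no edge jumps
over a mirror.

Let $\Lambda=\Lambda_n$, $n\ge4$, be the torus obtained by reducing $u_1$ and
$u_2$ modulo $2n$. A configuration on $\Lambda$ is a choice of height
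differences obeying \eqref{height} which sum to zero around each elementary
square. The height itself may be multivalued. Let $E_\Lambda$ be the lowest
eigenvalue of $H$ on $\Lambda$. For a density matrix $\rho$ define
\[
e(\rho)=\frac{\Tr\rho H-E_\Lambda}{|\Lambda|},\qquad\text{and put}\qquad
D_ih_x=h_{x+e_i}-h_{x-e_i}.
\]
The two steps are the following statements.

\begin{thm}\label{thm:stiff}
For every density matrix $\rho$ on $\Lambda$,
\begin{equation}\label{stiff}
\frac1{|\Lambda|}\sum_{x\in\Lambda}\sum_{i=1,2}
\big(\Tr\rho\,D_ih_x\big)^2\ \le\ C\,e(\rho)^{2/3}.
\end{equation}
\end{thm}

\begin{thm}\label{thm:scale}
In a translation invariant state on $\Z^2$ with energy density $e_0+e$,
\begin{equation}\label{scale}
\|h^L_x-h^L_y\|_2\le C\,\big(L^{-1/5}+L\,e^{1/3}\big)
\qquad\text{whenever }|x-y|_\infty\le2L .
\end{equation}
\end{thm}

\subsection{Paths and reflections}

Fix $i\in\{1,2\}$. Let $N_x^\pm$ be the set of neighbors $y$ of $x$ with
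$\pm(u_i(y)-u_i(x))\ge0$. Let $\Phi^\pm_{x,\up}$ be the indicator that
$h_y>h_x$ for all $y\in N_x^\pm$, and let $\Phi^\pm_{x,\dn}$ be the indicator
that $h_y<h_x$ for all such $y$. Then
\begin{equation}\label{P}
P_x=\sum_{s\in\{\up,\dn\}}\Phi^+_{x,s}\Phi^-_{x,s}.
\end{equation}

The differences $\Delta_{x,s}=\Phi^+_{x,s}-\Phi^-_{x,s}$ determine the
gradient of $h$ linearly. Indeed, a dimer between $x$ and $x\pm e_i$ forces the
two adjacent sides of the plaquette $x$ to be empty. If
$\alpha_{x,x+e_i}=\frac14$ this gives
$\Phi^\pm_{x,\dn}=\frac14-(h_{x\pm e_i}-h_x)$, and otherwise it gives
$\Phi^\pm_{x,\up}=\frac14+(h_{x\pm e_i}-h_x)$. So for dimers, in these two
cases respectively,
\begin{equation}\label{lin1}
D_ih_x=-\Delta_{x,\dn}\qquad\text{or}\qquad D_ih_x=\Delta_{x,\up}.
\end{equation}
For ice, $N_x^\pm$ has two elements and
$\Phi^\pm_{x,\up}-\Phi^\pm_{x,\dn}=\sum_{y\in N_x^\pm}(h_y-h_x)$. Hence
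\begin{equation}\label{lin2}
\Delta_{x,\up}-\Delta_{x,\dn}=
\begin{cases}D_1h_x+D_2h_x,& i=1,\\ D_1h_x-D_2h_x,& i=2.\end{cases}
\end{equation}

We next expand $Z=\Tr e^{-\beta H}$ in the usual Poisson series
(cf.~\cite{AN}). A \emph{path} $\gamma$ consists of an initial configuration
and finitely many marks in $\Lambda\times[0,\beta)$. A mark at $(x,\tau)$ is
one of the following:
\begin{itemize}
\item a \emph{jump}, up or down, which changes $h_x$ by $\pm1$ at time $\tau$
and has weight $d\tau$;
\item a \emph{rest}, of type $\up$ or $\dn$, which changes nothing and has
weight $v\,d\tau$.
\end{itemize}
The path is \emph{admissible} if each pair of neighbors $x,y$ satisfies two
conditions. First, $h_y-h_x$ obeys \eqref{height} at all times and returns to
its initial value at time $\beta$. Second, $h_y>h_x$ at every $\up$ rest of
$x$, and $h_y<h_x$ at every $\dn$ rest of $x$. Note that each condition
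concerns a single edge.

Write $d\gamma$ for the resulting measure on admissible paths. For any real
diagonal operator $W$,
\begin{equation}\label{FK}
\Tr e^{-\beta(H-W)}=\int e^{X}\,d\gamma,\qquad X=\int_0^\beta W(\tau)\,d\tau .
\end{equation}
We shall use the following bound for the probability measure proportional to
$e^Xd\gamma$:
\begin{equation}\label{holder}
\begin{minipage}{0.8\textwidth}
the joint intensity of $k$ jumps and $l$ rests, at prescribed sites and
distinct times, is at most $v^l$.
\end{minipage}
\end{equation}
To see this, let $K=H-W$. The intensity equals
$\Tr\big(\prod_m O_me^{-s_mK}\big)/\Tr e^{-\beta K}$, where each $O_m$ is some
$R_x$ or $vP_x$, and the $s_m\ge0$ add up to $\beta$. By H\"older's inequality
for traces this is at most $\prod_m\|O_m\|$.

We need a version of Gaussian domination for modified path measures. Suppose
that each site $x$ is given a bounded function $m_x\ge0$ of the marks at $x$,
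and two bounded functions $f^\pm_x$ of the path with values in a fixed real
separable Hilbert space. Assume that:
\begin{itemize}
\item $f^\pm_x$ depends only on the marks at $x$ and at the sites of
$N_x^\pm$, and on the initial values of $h_y-h_x$ for $y\in N_x^\pm$;
\item for every reflection $\theta$ in a mirror $\{u_i=j\}$, we have
$m_{\theta x}(\theta\gamma)=m_x(\gamma)$ and
$f^\pm_{\theta x}(\theta\gamma)=f^\mp_x(\gamma)$.
\end{itemize}
Let $\Pi$ be the set of even sites or the set of odd sites. For
$A\subset\Pi$ and vectors $g=(g_x)_{x\in A}$ define
\begin{equation}
Z(A,g)=\int\prod_{x\in A} m_x\,
\exp\big[f_x^+\cdot f_x^-+g_x\cdot(f_x^+-f_x^-)\big]\,d\gamma .
\end{equation}

\begin{lem}\label{lem:gd}
If $Z(A,0)\le Z\,e^{\kappa|A|}$ for all $A\subset\Pi$, then for all $A$ and $g$,
\[
Z(A,g)\le Z\,\exp\Big[\kappa|A|+\tfrac12\sum_{x\in A}\|g_x\|^2\Big].
\]
\end{lem}

\begin{proof}
We follow the scheme of~\cite{FSS,FILS}. Put
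$\widehat Z(A,g)=Z(A,g)\exp[-\kappa|A|-\frac12\sum_x\|g_x\|^2]$.

A reflection of the torus fixes a pair of mirrors
$M=\{u_i=j\}\cup\{u_i=j+n\}$, which divides the torus into two halves. The
\emph{mirror data} of a path are its marks on $M$ and the initial height
differences between consecutive sites of each mirror. Given these data,
$d\gamma$ is a product of measures on the two halves, which are reflections of
each other. The factor belonging to a site $x\notin M$ depends on the mirror
data and on one half only. For $x\in M$, the functions $f_x^+$ and $f_x^-$
depend on the mirror data and on opposite halves.

For $x\in A\cap M$ we use the identity
\[
e^{f^+\cdot f^-+g\cdot(f^+-f^-)-\frac12\|g\|^2}
=e^{\frac12\|f^+\|^2}e^{\frac12\|f^-\|^2}\;
\E\big[e^{iG(f^+)}\,e^{-iG(f^-)}\,e^{-iG(g)}\big],
\]
with an independent standard Gaussian process $G=G_x$ on the Hilbert space for
each such $x$. Integrate over the two halves, and apply the Schwarz inequality
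in the mirror data and the $G_x$. The phases $e^{-iG_x(g_x)}$ drop out, and we
obtain
\[
Z(A,g)^2\le e^{\sum_{x\in A\cap M}\|g_x\|^2}\;Z(A',g')\,Z(A'',g'').
\]
Here $(A',g')$ agrees with $(A,g)$ on the first open half and is extended to
the other by reflection, with $g'_{\theta x}=-g_x$. On the mirrors,
$A'\cap M=A\cap M$ and $g'=0$. The pair $(A'',g'')$ is built in the same way
from the second half. Since $|A'|+|A''|=2|A|$, this reads
\begin{equation}\label{refl}
\widehat Z(A,g)^2\le\widehat Z(A',g')\,\widehat Z(A'',g'').
\end{equation}

Now maximize $\widehat Z$ over the finite family of pairs in which each vector
is either zero or plus or minus one of the given vectors. Choose a maximizer
with the fewest nonzero vectors. If it had a nonzero vector, we could apply
\eqref{refl} with $M$ passing through that site. Both reflected pairs would
be maximizers, and one of them would have fewer nonzero vectors. So the
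maximum is attained at $g=0$, where $\widehat Z\le Z$ by assumption.
\end{proof}

\subsection{The cost of a tilt}

The next lemma is the central estimate.

\begin{lem}\label{lem:key}
Let $0<\delta\le1$, $s\in\{\up,\dn\}$ and $A\subset\Pi$. Let
$\varepsilon_x=\pm\delta^2$ for $x\in A$, with arbitrary signs. Then
\begin{equation}\label{key}
H-\sum_{x\in A}\varepsilon_x\Delta_{x,s}\ \ge\ E_\Lambda-C\,\delta^3|A| .
\end{equation}
\end{lem}

\begin{proof}
Let $W=\sum_{x\in A}\varepsilon_x\Delta_{x,s}$, and let $X$ be as in
\eqref{FK}. We will show that
\begin{equation}\label{goal}
\int e^X\,d\gamma\le Z\,e^{C\beta\delta^3|A|}
\end{equation}
whenever $\beta$ is a multiple of $\delta$. Letting $\beta\to\infty$ then
gives \eqref{key}.

\medskip
\noindent\emph{The case $v>\delta$.} Here the potential supplies the
attraction. Let $m_x$ be the indicator that $x$ has no rests, and let
\[
f^\pm_x=\sqrt v\,\big(\Phi^\pm_{x,s'}(\tau)\big)_{s',\tau}
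\ \in\ L^2(\{\up,\dn\}\times[0,\beta)).
\]
By \eqref{P}, summing over the rests at $x$ produces the factor
$e^{f_x^+\cdot f_x^-}$. Hence the hypothesis of Lemma~\ref{lem:gd} holds with
$\kappa=0$. Let $g_x$ equal $\varepsilon_x/\sqrt v$ where $s'=s$, and zero
elsewhere. Then $Z(A,g)=\int e^Xd\gamma$ and
$\|g_x\|^2=\beta\delta^4/v\le\beta\delta^3$, so \eqref{goal} follows.

\medskip
\noindent\emph{The case $0\le v\le\delta$.} We shall remove half the weight of
the short excursions of $h_x$ and restore it in the form of an attraction.

\smallskip
\emph{Step 1: the modified measure.} Divide $[0,\beta)$ into intervals $I$ of
length $\delta$. A \emph{cell} is a pair $q=(x,I)$ with $x\in A$. There are
$\beta|A|/\delta$ cells. A cell is \emph{empty} if $x$ has no marks in $I$. It
carries an \emph{excursion} if the marks of $x$ in $I$ consist of exactly two
jumps, in opposite directions. The possible excursions form the space
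\[
\mathcal X_I=\{(s',\tau,\tau'):\ s'\in\{\up,\dn\},\ \tau,\tau'\in I,\ \tau<\tau'\},
\]
where $s'$ is the direction of the first jump. With the weight
$d\tau\,d\tau'$, each direction has mass $\delta^2/2$.

For an empty cell $q$, let $\chi^\pm_q\in L^2(\mathcal X_I)$ be the indicator
of those excursions whose insertion would violate no admissibility condition
on the edges from $x$ to $N_x^\pm$. For a nonempty cell let $\chi_q^\pm=0$.
The total weight of the excursions which can be inserted into an empty cell is
\[
K_q=\chi_q^+\cdot\chi_q^-\in[0,\delta^2].
\]
In the Hilbert space $\bigoplus_IL^2(\mathcal X_I)$ set
\[
f_x^\pm=\tfrac1{\sqrt2}\,\big(\chi^\pm_{(x,I)}\big)_I,\qquad
g_x=\frac{2\sqrt2\,\varepsilon_x}{\delta}\;{\bf 1}[s'=s],
\]
and let $m_x=2^{-k}$, where $k$ is the number of cells at $x$ which carry an
excursion. These functions have the locality and covariance required in
Lemma~\ref{lem:gd}. Moreover
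\begin{equation}\label{gnorm}
\|g_x\|^2=4\beta\delta^3,\qquad
f_x^+\cdot f_x^-=\tfrac12\sum_IK_{(x,I)},\qquad
g_x\cdot(f_x^+-f_x^-)=\sum_IY_{(x,I)},
\end{equation}
where $Y_q$ is $\varepsilon_x\delta$ times the average of $\chi_q^+-\chi_q^-$
over the excursions of direction $s$. In particular $|Y_q|\le\delta^3$. Put
$Y=\sum_qY_q$.

\smallskip
\emph{Step 2: resummation.} Call an excursion \emph{removable} if the path
remains admissible when it is deleted. Let $B$ be the number of cells which
carry an excursion that is not removable.

No two sites of $A$ are neighbors, the admissibility conditions concern single
edges, and an excursion does not alter the heights outside its own interval.
Therefore inserting or deleting a removable excursion in one cell changes
neither $\chi^\pm$ nor removability in any other cell. We may thus group the
paths according to the path obtained by deleting all removable excursions, and
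sum over the insertions cell by cell. Write $\int^\circ$ for the integral over
paths with no removable excursion. Then
\begin{align*}
Z(A,g)&=\int^\circ2^{-B}\prod_{q\ \rm empty}
\Big(e^{Y_q+K_q/2}+\tfrac12K_q\Big)\,d\gamma,\\
\int e^Y2^{-B}\,d\gamma&=\int^\circ2^{-B}\prod_{q\ \rm empty}
\Big(e^{Y_q}+K_q\Big)\,d\gamma .
\end{align*}
Corresponding factors are at least $e^{-1}$, and they differ by
\[
e^{Y_q}(e^{K_q/2}-1)-\tfrac12K_q=O(K_q^2+K_q|Y_q|)=O(\delta^4).
\]
Counting the cells, we get
\begin{equation}\label{compare}
\Big|\log Z(A,g)-\log\int e^Y2^{-B}\,d\gamma\Big|\le C\beta\delta^3|A| .
\end{equation}
The same computation applies to every subset $A'\subset\Pi$ with $g=0$ and
$Y=0$. It gives $Z(A',0)\le Ze^{C\beta\delta^3|A'|}$. So
Lemma~\ref{lem:gd} applies with $\kappa=C\beta\delta^3$. Together with
\eqref{gnorm} and \eqref{compare}, it yields
\begin{equation}\label{upper}
\int e^Y2^{-B}\,d\gamma\le Z\,e^{C\beta\delta^3|A|}.
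\end{equation}

\smallskip
\emph{Step 3: return to the original field.} Let $\E_W$ denote expectation in
the probability measure proportional to $e^Xd\gamma$. By Jensen's inequality,
\begin{equation}\label{jensen}
\log\int e^X\,d\gamma\le\log\int e^Y2^{-B}\,d\gamma+\E_W|X-Y|+\E_WB .
\end{equation}

Write $X=\sum_qX_q$, with
$X_{(x,I)}=\varepsilon_x\int_I\Delta_{x,s}(\tau)\,d\tau$. If neither $x$ nor
any of its neighbors has a mark in $I$, then
$\chi_q^\pm(s,\cdot,\cdot)=\Phi^\pm_{x,s}$, and so $X_q=Y_q$. By
\eqref{holder} the opposite event has probability at most
$5(1+v)\delta\le10\delta$. Since $|X_q-Y_q|\le2\delta^3$, each cell contributes
at most $20\delta^4$ to $\E_W|X-Y|$.

Now consider an excursion at $x$ with jump times $\tau<\tau'$. For every
neighbor $y$, the difference $h_y-h_x$ has the same value just after $\tau$ as
just before $\tau'$, because $x$ is an extremum of the same kind at these two
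moments. Thus $y$ makes an even number of jumps in between. If no neighbor has
any mark in between, the excursion is removable. A cell counted by $B$
therefore contains two jumps of $x$, together with either two jumps or one
rest of some neighbor. By \eqref{holder} its probability is at most
\[
4\cdot\frac{\delta^2}2\Big(\frac{\delta^2}2+v\delta\Big)\le3\delta^4,
\]
where we used $v\le\delta$.

The last two terms of \eqref{jensen} thus add up to at most
$23\beta\delta^3|A|$. With \eqref{upper}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
Let $C_0\ge1$ be the constant in \eqref{key}, and put
$d_x=\Tr\rho\,\Delta_{x,s}\in[-1,1]$. Given $\lambda\in(0,1]$, apply
Lemma~\ref{lem:key} with
\[
A=\{x\in\Pi:|d_x|>\lambda\},\qquad\delta=\lambda/(2C_0),\qquad
\varepsilon_x=\delta^2\operatorname{sign}d_x .
\]
Taking the expectation in $\rho$ gives
$\delta^2\lambda|A|\le|\Lambda|\,e(\rho)+C_0\delta^3|A|$. Hence
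$|A|\le C|\Lambda|\,e(\rho)\lambda^{-3}$, and
\[
\frac1{|\Lambda|}\sum_{x\in\Pi}d_x^2
\le\int_0^1 2\lambda\,\min\{1,\,Ce(\rho)\lambda^{-3}\}\,d\lambda
\le C\,e(\rho)^{2/3}.
\]
This holds for both choices of $\Pi$, of $s$ and of $i$. By \eqref{lin1} and
\eqref{lin2}, it implies \eqref{stiff}.
\end{proof}

\subsection{From energy to fluctuations}

We first transfer an infinite volume state to the torus. The hard constraints
make this less than automatic, and the reflections take care of it. Let
$Q_n=\{x:0\le u_1,u_2\le n\}$, regarded as a subset of either $\Z^2$ or
$\Lambda_n$.\begin{lem}\label{lem:torus}
We have $E_{\Lambda_n}/|\Lambda_n|\to e_0$. Given a translation invariant
state with energy density $e_0+e$, there are density matrices $\rho_n$ on
$\Lambda_n$ with $e(\rho_n)\to e$, under which the height differences in
$Q_n$ have the same law as in the given state.
\end{lem}

\begin{proof}
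Restrict the state to the edges of $Q_n$. Let $\zeta$ denote the heights,
modulo a common constant, on the boundary of $Q_n$, where $u_1$ or $u_2$ is $0$
or $n$. For interior sites $x$, the operators $R_x$ and $P_x$ commute with
$\zeta$. We may therefore discard the matrix elements between different values
of $\zeta$. This changes neither the expectations of these operators nor the
law of the heights, and it leaves a mixture $\sum_\zeta p_\zeta\rho_\zeta$.

The torus is covered by four reflected copies of $Q_n$, and every edge lies in
one of them. Four height functions with the same $\zeta$ fit together into a
configuration on $\Lambda_n$. Let
$\rho_n=\sum_\zeta p_\zeta\,\rho_\zeta^{\otimes4}$. Each interior site of each
copy has energy $e_0+e$, and there are $O(n)$ other sites. Hence
$\Tr\rho_nH/|\Lambda_n|\to e_0+e$.

Taking $e=0$ gives $\limsup E_{\Lambda_n}/|\Lambda_n|\le e_0$. Conversely,
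every limit point of translation invariant ground states on the tori is a state
on $\Z^2$. So $\liminf E_{\Lambda_n}/|\Lambda_n|\ge e_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Let $\xi=h^L_x-h^L_y$. It is determined by the height differences within a
square $S$ of $4L\times4L$ sites. We record two of its properties.

First, a flip at a site $p$ changes $\xi$ by $\pm w(p)$, where $w$ is the
difference of two uniform distributions on $4L^2$ sites. Thus
\begin{equation}\label{w}
\sum_pw(p)^2\le L^{-2}.
\end{equation}

Second, pairing consecutive increments shows that $h^L_{p+e_i}-h^L_p$ is
$(2L)^{-2}$ times a sum of $2L^2$ distinct terms $D_ih_{p'}$. We can pass from
$y$ to $x$ in at most $4L$ such steps while the averaging square stays in $S$.
By the Schwarz inequality, every density matrix $\rho$ satisfies
\begin{equation}\label{g}
(\Tr\rho\,\xi)^2\le4\sum_{p\in S}\sum_{i=1,2}(\Tr\rho\,D_ih_p)^2 .
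\end{equation}

Take $\rho_n$ from Lemma~\ref{lem:torus}, with $n$ large. Let $\mathcal Z$ be
the set of $z\in(4L\Z)^2$ with $S+z\subset Q_n$. The squares $S+z$ are
disjoint, and $c|\Lambda|L^{-2}\le|\mathcal Z|\le|\Lambda|L^{-2}$. Let $\xi_z$
and $w_z$ be the translates of $\xi$ and $w$. Under $\rho_n$, each $\xi_z$ has
the law which $\xi$ has in the given state.

We now measure all the $\xi_z$ with precision $\sigma$. For
$r\in\mathbb R^{\mathcal Z}$ put
\[
M_r=\prod_{z\in\mathcal Z}(2\pi\sigma^2)^{-1/4}\,e^{-(\xi_z-r_z)^2/4\sigma^2},
\qquad p(r)=\Tr M_r\rho_nM_r,\qquad\rho^r=\frac{M_r\rho_nM_r}{p(r)} .
\]
On the diagonal this has a classical meaning. Sample a configuration from
$\rho_n$, and let $r_z$ be $\xi_z$ plus an independent centered Gaussian of
variance $\sigma^2$. Then $r$ has density $p$, and the diagonal of $\rho^r$ is
the conditional law of the configuration given $r$.

The energy cost of the measurement is computed as in the IMS localization
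formula. A Gaussian integration gives $\E\Tr\rho^rP_p=\Tr\rho_nP_p$ and
\[
\E\,\Tr\rho^rR_p=\exp\Big[-\sum_z\frac{w_z(p)^2}{8\sigma^2}\Big]\,\Tr\rho_nR_p .
\]
Since $\|R_p\|\le1$, it follows from \eqref{w} that
\begin{equation}\label{cost}
\E\,e(\rho^r)\le e(\rho_n)+\frac{|\mathcal Z|}{8\sigma^2L^2|\Lambda|}
\le e(\rho_n)+\frac1{\sigma^2L^4}.
\end{equation}

The conditional mean $\Tr\rho^r\xi_z$ estimates $\xi_z$ at least as well as
$r_z$ does, in mean square. Hence
\[
\langle\xi^2\rangle\le\sigma^2+\E\,(\Tr\rho^r\xi_z)^2 .
\]
Average this over $z\in\mathcal Z$. Use \eqref{g}, apply
Theorem~\ref{thm:stiff} to each $\rho^r$, and then use Jensen's inequality and
\eqref{cost}. The result is
\[
\langle\xi^2\rangle\le\sigma^2+C\,\frac{|\Lambda|}{|\mathcal Z|}\,
\E\,e(\rho^r)^{2/3}
\le\sigma^2+CL^2\Big(e(\rho_n)+\frac1{\sigma^2L^4}\Big)^{2/3}.
\]
Let $n\to\infty$ and choose $\sigma=L^{-1/5}$. This gives
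$\langle\xi^2\rangle\le C(L^{-2/5}+L^2e^{2/3})$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We use Theorem~\ref{thm:scale} with $e=0$. The square defining $h_x^{2L}$ is
the union of four squares of half its side. Therefore
\begin{equation}\label{dyadic}
\|h^{2L}_x-h^L_x\|_2\le C\,L^{-1/5},
\end{equation}
which is summable over the powers of $2$. Given $x$, $y$ and $L$, choose a
power $L'\ge L$ with $|x-y|_\infty\le2L'$. Then
\[
\|h^L_x-h^L_y\|_2\le\|h^L_x-h^{L'}_x\|_2+\|h^{L'}_x-h^{L'}_y\|_2
+\|h^{L'}_y-h^L_y\|_2\le C\,L^{-1/5}.
\]
The first bound in \eqref{bounded} follows from the case $L=1$, since
$|h_x-h^1_x|\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
a. This is the argument of~\cite{AGL}: we construct a covariant antiderivative
and take its fractional part. (For classical surfaces, compare the height
offset variables of~\cite{Sh}.) By \eqref{bounded} and \eqref{dyadic}, almost
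surely the limits
\[
\mathcal E_x=\lim_{L\to\infty}\,(h_x-h^L_x)
\]
exist for all $x$ and satisfy $\mathcal E_y-\mathcal E_x=h_y-h_x$. Let
$\Omega_0$ be the set of configurations for which this is so. It is
translation invariant, and on it $\Psi=\exp[2\pi i(\mathcal E_0+\frac18)]$.

By \eqref{height}, $\mathcal E_{e_i}\equiv\mathcal E_0+\alpha_{0,e_i}$ modulo
$1$. For ice, $\mathcal E_0\circ T_{e_i}=\mathcal E_{e_i}\equiv\mathcal
E_0+\frac12$. For dimers, $\mathcal E_0\circ T_{e_i}=-\mathcal E_{e_i}$, which
is $-\mathcal E_0-\frac14$ for $i=1$ and $-\mathcal E_0-\frac34$ for $i=2$,
modulo $1$. These relations are \eqref{cyc}.

\smallskip
b. Summing \eqref{dyadic} gives $\|\Psi-\Psi_L\|_2\le CL^{-1/5}$. For the
stated $a$, \eqref{cyc} shows that $\overline\Psi\,(\Psi\circ T_a)$ equals the
stated sign. This proves \eqref{lro}.

\smallskip
c. Let $F$ be a set of configurations which is invariant under $(2\Z)^2$, with
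$0<\mu(F)<1$. Choose local indicator functions $\varphi_k$ which converge to
${\bf 1}_F$ in $L^2(\mu)$. By translating them, we can arrange that their
supports move off to infinity. For a local observable $O$ set
\[
\langle O\rangle_F=\frac1{\mu(F)}\lim_{k\to\infty}\langle O\varphi_k\rangle .
\]
The limit exists and does not depend on the approximation, because
$|\langle O\varphi\rangle|\le\|O\|\,\|\varphi\|_2$ for diagonal $\varphi$. It
is a positive functional, because $\varphi_k$ eventually commutes with $O$. So
$\langle\cdot\rangle_F$ is a state, invariant under $(2\Z)^2$, with measure
$\mu(\cdot\,|F)$. We have
\[
\langle\cdot\rangle=\mu(F)\,\langle\cdot\rangle_F
+\mu(F^c)\,\langle\cdot\rangle_{F^c}.
\]
Neither component can have energy density below $e_0$, so both are ground
states.

Take $F=\{0\le\arg\Psi<\pi\}$. The translation under which $\Psi$ changes sign
exchanges $F$ and $F^c$. This gives the first assertion.

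For dimers, the geometric reflection $(x_1,x_2)\mapsto(x_2,x_1)$ of the
covering is also a symmetry of $H$. It replaces $h_{(x_1,x_2)}$ by
$-h_{(x_2,x_1)}$ and preserves $\Omega_0$. It therefore sends $\mathcal E_0$ to
$-\mathcal E_0$, and $\Psi$ to $i\overline\Psi$. Composing it with $T_{e_1}$
gives a symmetry which multiplies $\Psi$ by $\pm i$. Let $F$ be the event that
$\Psi$ lies in a half-open quarter circle of positive probability. The images
of $\langle\cdot\rangle_F$ under the powers of this symmetry are four ground
states, in which $\Psi$ lies in four disjoint arcs.
\end{proof}

\section{Extensions}

\subsection{States of low energy}

Theorem~\ref{thm:scale} applies to every translation invariant state. If the
energy density is $e_0+te$, then summing \eqref{scale} over dyadic scales gives
\[
\|h^L_x-h^L_y\|_2\le C\,\big(L^{-1/5}+(L+|x-y|)\,e^{1/3}\big).
\]
So the crystalline correlations persist at least up to distances of order
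$e^{-1/3}$. For example, a ground state at $V>0$, when measured with the $V=0$
Hamiltonian, has $e\le V/t$. This is a statement about finite distances only,
and it does not prove order for $V>0$.

\subsection{Order by disorder in a frustrated magnet}

Consider the fully frustrated Ising model on the square lattice in a transverse
field, with the spins placed on our sites. Let $n_b=1$ mark a bond $b$ across
which the coupling is unsatisfied. Each vertex then meets an odd number of
marked bonds, and up to a constant the Hamiltonian is
\[
J\sum_bn_b-\Gamma\sum_xU_x,\qquad J,\Gamma>0,
\]
where $U_x$ reverses the four variables $n_b$ around $x$. The number $\nu$ of
marked bonds per site is at least $\frac12$, with equality only for dimer
coverings.

Let $e_0\le0$ be the dimer ground state energy density for $t=1$ and $V=0$.
Using a dimer ground state as a trial state, we find that every translation
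invariant energy minimizer satisfies
\[
J(\nu-\tfrac12)-\Gamma\langle U_x\rangle\le\Gamma e_0 .
\]
Hence $\nu-\frac12\le\Gamma/J$ and $-\langle U_x\rangle\le e_0$. Any limit of
such states as $\Gamma/J\to0$ obeys the dimer constraint, so that in it
$\langle U_x\rangle=\langle R_x\rangle$. The limit is thus a ground state of
\eqref{H} with $V=0$, and it is crystalline by Theorem~\ref{thm:2}. An
infinitesimal transverse field therefore selects crystals out of the
exponentially many classical ground states.

To prove order at a fixed small $\Gamma/J$, or in the $SU(N)$ antiferromagnet
at a fixed large $N$, one would need Theorem~\ref{thm:stiff} for a height
function which is only quasi-local. We leave this open.

\begin{thebibliography}{99}\small

\bibitem{AGL} M. Aizenman, S. Goldstein and J. L. Lebowitz, Bounded
fluctuations and translation symmetry breaking in one-dimensional particle
systems, J. Stat. Phys. 103 (2001) 601.

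\bibitem{AN} M. Aizenman and B. Nachtergaele, Geometric aspects of quantum
spin states, Commun. Math. Phys. 164 (1994) 17.

\bibitem{ADW} M. Aizenman, H. Duminil-Copin and S. Warzel, Dimerization and
N\'eel order in different quantum spin chains through a shared loop
representation, Ann. Henri Poincar\'e 21 (2020) 2737.

\bibitem{AJJ} M. Aizenman, S. Jansen and P. Jung, Symmetry breaking in
quasi-1D Coulomb systems, Ann. Henri Poincar\'e 11 (2010) 1453.

\bibitem{RK} D. S. Rokhsar and S. A. Kivelson, Superconductivity and the
quantum hard-core dimer gas, Phys. Rev. Lett. 61 (1988) 2376.

\bibitem{RS} N. Read and S. Sachdev, Some features of the phase diagram of the
square lattice $SU(N)$ antiferromagnet, Nucl. Phys. B 316 (1989) 609.

\bibitem{Pol} A. M. Polyakov, Quark confinement and topology of gauge
theories, Nucl. Phys. B 120 (1977) 429.

\bibitem{FK} E. Fradkin and S. Kivelson, Short range resonating valence bond
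theories and superconductivity, Mod. Phys. Lett. B 4 (1990) 225.

\bibitem{Sa} S. Sachdev, Spin-Peierls ground states of the quantum dimer
model: a finite-size study, Phys. Rev. B 40 (1989) 5204.

\bibitem{LCR} P. W. Leung, K. C. Chiu and K. J. Runge, Columnar dimer and
plaquette resonating-valence-bond orders in the quantum dimer model, Phys.
Rev. B 54 (1996) 12938.

\bibitem{Sy} O. F. Sylju{\aa}sen, Plaquette phase of the square-lattice
quantum dimer model, Phys. Rev. B 73 (2006) 245105.

\bibitem{RPM} A. Ralko, D. Poilblanc and R. Moessner, Generic mixed
columnar-plaquette phases in Rokhsar--Kivelson models, Phys. Rev. Lett. 100
(2008) 037201.

\bibitem{Ba} D. Banerjee, M. B\"ogli, C. P. Hofmann, F.-J. Jiang, P. Widmer
and U.-J. Wiese, Interfaces, strings, and a soft mode in the square lattice
quantum dimer model, Phys. Rev. B 90 (2014) 245143.

\bibitem{SMP} N. Shannon, G. Misguich and K. Penc, Cyclic exchange, isolated
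states, and spinon deconfinement in an XXZ Heisenberg model on the
checkerboard lattice, Phys. Rev. B 69 (2004) 220403.

\bibitem{BJWW} D. Banerjee, F.-J. Jiang, P. Widmer and U.-J. Wiese, The
$(2+1)$-d $U(1)$ quantum link model masquerading as deconfined criticality,
J. Stat. Mech. (2013) P12010.

\bibitem{GL} A. Giuliani and E. H. Lieb, Columnar phase in quantum dimer
models, J. Phys. A 48 (2015) 235203.

\bibitem{Ha} M. B. Hastings, Lieb--Schultz--Mattis in higher dimensions,
Phys. Rev. B 69 (2004) 104431.

\bibitem{GM} M. G\"opfert and G. Mack, Proof of confinement of static quarks
in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling
constant, Commun. Math. Phys. 82 (1982) 545.

\bibitem{Pe} R. Peled, High-dimensional Lipschitz functions are typically
flat, Ann. Probab. 45 (2017) 1351.

\bibitem{PS} R. Peled and Y. Spinka, Long-range order in discrete spin
systems, arXiv:2010.03177.

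\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, Commun. Math. Phys. 50 (1976)
79.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase
transitions and reflection positivity I, Commun. Math. Phys. 62 (1978) 1.

\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, Phase transitions in
quantum spin systems with isotropic and nonisotropic interactions, J. Stat.
Phys. 18 (1978) 335.

\bibitem{KLS} T. Kennedy, E. H. Lieb and B. S. Shastry, The XY model has
long-range order for all spins and all dimensions greater than one, Phys. Rev.
Lett. 61 (1988) 2582.

\bibitem{PiSt} L. Pitaevskii and S. Stringari, Uncertainty principle, quantum
fluctuations, and broken symmetries, J. Low Temp. Phys. 85 (1991) 377.

\bibitem{Th} W. P. Thurston, Conway's tiling groups, Amer. Math. Monthly 97
(1990) 757.

\bibitem{Sh} S. Sheffield, Random surfaces, Ast\'erisque 304 (2005).

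\bibitem{KOS} R. Kenyon, A. Okounkov and S. Sheffield, Dimers and amoebae,
Ann. of Math. 163 (2006) 1019.

\end{thebibliography}

\end{document}
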